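# Utility Design for Network Formation: The Price of Stability of Undirected Networks Is $O(\log\log n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a network design game, $n$ agents connect their terminals and split the cost of each edge equally among its users. The best Nash equilibrium costs at most $H(n)\approx\ln n$ times the optimum, and this is tight for directed networks. Whether undirected networks admit a bound of smaller order has been open since the model was introduced in 2004. We show that their price of stability is $O(\log\log n)$, for arbitrary terminal pairs. In the proof, a linear program indexed by edge loads bounds the efficiency, and a designed cost sharing rule generates its constraints. When all agents have the same destination, a second design gives $(1+\varepsilon)$-approximate equilibria within a factor $O(1+\log(1/\varepsilon))$ of the optimum, for every $n$. Our main bound holds for every minimizer of Rosenthal's potential, and for these equilibria it is tight up to a factor $O(\log\log\log n)$.

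## I. Introduction

Communication and transportation networks are often built by many self-interested users who share the cost of common infrastructure. The standard model for this situation is the network design game of Anshelevich et al. [1]. Its worst equilibria can be $n$ times more expensive than the optimum. Attention has therefore centered on the *price of stability*, the ratio between the cost of the best equilibrium and the optimum. This ratio is at most the harmonic number $H(n)$, and directed networks attain the bound [1]. The undirected case was left open in [1]. For arbitrary terminal pairs, the known upper bounds are still $(1-o(1))\ln n$ [4], [5], while the best lower bound is about $2.245$ [6].

A separate line of work, due to Paccagnan, Chandan and Marden [2], [3], studies the price of anarchy of resource allocation problems. It treats the function that generates the agents' utilities as a design variable, and bounds efficiency by a linear program whose dual constraints are checked one resource at a time. In network design the agents' costs are fixed, but one can still design auxiliary costs, either to analyze an equilibrium or to select one. We address two questions, the second by such a selection:

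- i) Is the price of stability of undirected networks $o(\log n)$?
- ii) Can the dependence on $n$ be removed if agents ignore very small gains?

**Contributions.** We obtain the following results.

1. For general undirected networks, the price of stability is $O(\log\log n)$ (Theorem 1). This answers question i). We know of no earlier $o(\log n)$ bound.
2. For multicast networks, the price of stability is at most $2\ln H(n)+8$, which improves the $O(\log n/\log\log n)$ bound of [7]. For $(1+\varepsilon)$-approximate equilibria it is at most $2\ln(1+18/\varepsilon)+8$ (Theorem 2 and Corollary 1). This answers question ii) for multicast networks.
3. Minimizers of Rosenthal's potential can cost $\Omega(\log\log n/\log\log\log n)$ times the optimum, even in broadcast networks (Theorem 3). Together with Theorem 1, this nearly closes the gap between $\Omega(\sqrt{\log\log n})$ and $O(\sqrt{\log n})$ left in [12].

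**Organization.** Section II sets up the model and the method. Sections III, IV and V treat general, multicast and broadcast networks. The appendices contain the proofs.

**Notation.** We write $[n]=\{1,\dots,n\}$ and $H(j)=\sum_{m=1}^j 1/m$, with $H(0)=0$. We often use $H(y)-H(x)\le\ln(y/x)$ for $y\ge x\ge1$. The indicator of a condition is $\mathbb 1[\cdot]$. Paths are identified with their edge sets.

## II. Problem formulation and performance metrics

### A. Problem formulation

Consider a finite undirected graph, possibly with parallel edges, in which edge $e$ has cost $c_e>0$. There are $n\ge2$ agents. Agent $i$ has distinct terminals $s_i,t_i$ in the same component, and chooses a simple path $a_i$ between them. The *load* $|a|_e$ is the number of agents that use $e$ in the allocation $a=(a_1,\dots,a_n)$. The system cost and the cost of agent $i$ are

$$C(a)=\sum_{e:\,|a|_e>0}c_e,\qquad J_i(a)=\sum_{e\in a_i}\frac{c_e}{|a|_e}.$$

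Let $a^{\rm opt}$ minimize $C$. An allocation $a$ is a *$(1+\varepsilon)$-approximate equilibrium* if

$$J_i(a)\le(1+\varepsilon)J_i(a_i',a_{-i})$$

for every agent $i$ and every $s_i$–$t_i$ path $a_i'$. Nash equilibria correspond to $\varepsilon=0$. The price of stability is

$${\rm PoS}(n)=\sup\ \min_{a\text{ Nash}}\frac{C(a)}{C(a^{\rm opt})},$$

where the supremum ranges over all games with $n$ agents.

A game is *multicast* if all $t_i$ equal one root $r$. It is *broadcast* if, in addition, every other vertex is the source of exactly one agent. We write ${\rm PoS}^{\rm mult}_\varepsilon(n)$ for the price of stability of $(1+\varepsilon)$-approximate equilibria in multicast games.

### B. A utility design approach

Following [2], [3], a *mechanism* is a function $f:\{1,2,\dots\}\to\mathbb R_{>0}$ with $f(1)=1$. It charges $c_ef(|a|_e)$ to each user of $e$. Its Rosenthal potential [13] is

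$$\Phi_f(a)=\sum_e c_eF(|a|_e),\qquad F(j)=\sum_{m=1}^jf(m).$$

The true costs come from the equal share mechanism $f(j)=1/j$, for which $F=H$. We denote its potential by $\Phi$. A unilateral deviation changes $\Phi$ by exactly the change in the deviating agent's cost. Hence every minimizer of $\Phi$ is a Nash equilibrium.

We summarize an allocation by its *load profile*

$$\theta(j)=\frac{1}{C(a^{\rm opt})}\sum_{e:\,|a|_e=j}c_e,\qquad j\ge1.$$

Then $C(a)/C(a^{\rm opt})=\sum_j\theta(j)$, and $\theta(j)=0$ for $j>n$. Our task is to find linear constraints on $\theta$.

### C. Two preliminary results

The first lemma collects standard properties of potential minimizers.

**Lemma 1.** *Let $f$ be strictly decreasing and let $a$ minimize $\Phi_f$.*

- *i) $C(a)\le F(n)\,C(a^{\rm opt})$.*
- *ii) If two vertices lie on both $a_i$ and $a_h$, the two paths coincide between them.*

The second bounds the linear program to which both of our upper bounds reduce.

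**Lemma 2.** *Let $f$ be a mechanism and let $\beta,\gamma\ge0$. If $\theta\in\mathbb R^n_{\ge0}$ satisfies*

$$\sum_{j\le k}F(j)\theta(j)\le\beta F(k)+\gamma\qquad\forall k\in[n],$$

*then $\sum_j\theta(j)\le\beta(1+\ln F(n))+\gamma$.*

## III. The case of general networks

In this section the terminal pairs are arbitrary. The argument of [1] uses a single constraint, $\sum_jH(j)\theta(j)\le H(n)$, obtained by moving all agents to the optimum. We derive one constraint for each load threshold $k$. Set

$$q=\lceil\log_2(2n^2)\rceil,\qquad A=25q^3,\qquad\alpha=\ln(1+A).$$

**Theorem 1 (PoS for general networks).**

*i) The load profile of every minimizer of $\Phi$ is feasible for the linear program*

$$
\begin{aligned}
C^\star=\max_{\theta\in\mathbb R^n_{\ge0}}\ &\sum_j\theta(j)\\
\text{s.t. }\ &\sum_{j\le k}H(j)\theta(j)-\alpha\!\!\sum_{k<j\le A^3k}\!\!\theta(j)\le H(k)+2\alpha+1\quad\forall k\in[n],
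\end{aligned}\tag{1}
$$

*where $\theta(j)=0$ for $j>n$.*

*ii) $C^\star\le30\ln q+36$. In particular,*

$${\rm PoS}(n)\le30\ln\lceil\log_2(2n^2)\rceil+36=O(\log\log n).$$

The $k$-th constraint comes from a joint deviation that abandons nearly all edges of load at most $k$ outside the optimal network. To construct it, we set $K=Ak$ and measure lengths with the truncated mechanism

$$f(j)=\frac1{\min(j,K)}.\tag{2}$$

We keep the optimal network and the paths of a random $1/K$ fraction of the agents. The remaining pieces of paths are rerouted through a spanner, which is a sparse subgraph that approximately preserves distances.

The choice (2) serves two purposes. It makes the retained network short, and it keeps the rerouted traffic small compared with loads far above $K$. The spanner loses factors of order $\log n$. The potential is logarithmic in the load, so these losses enter (1) only through $\alpha=O(\log\log n)$.

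**Remark 1.** The bound on ${\rm PoS}(n)$ extends to edges of zero cost. Add $\delta$ to every cost and let $\delta\to0$. There are finitely many allocations, so one of them minimizes the perturbed potential along a subsequence. In the limit it minimizes $\Phi$ and satisfies the same bound.

### A. Comparison with existing results

For arbitrary terminal pairs, the bound $H(n)$ was lowered to $(1-\Theta(n^{-4}))H(n)$ in [4], and to about $H(n/2)$ for large $n$ in [5]. Bounds of smaller order required a common root:

- For multicast games, Li [7] proved $O(\log n/\log\log n)$.
- For broadcast games, the bound went from $O(\log\log n)$ [8] to $O(\log\log\log n)$ [9] and then to $O(1)$ [10].
- The constant bound was extended to multicast games on quasi-bipartite graphs in [11].

Theorem 1 needs neither a common root nor any restriction on the non-terminal vertices.

**Remark 2.** Several ingredients of the proof have earlier sources. Joint deviations along the optimal network appear in [8]–[10]. Building a backbone from sampled demands is the sample-and-augment idea of [16]. The spanner lemma in Appendix B is a variant of the girth arguments of [17], [18]. Linear programming duality was applied to the efficiency of equilibria in [14], before [2], [3].

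## IV. The case of multicast networks

We now use the mechanism to select the allocation. For $\eta>0$, the mechanism

$$f(j)=j^{-1-\eta}\tag{3}$$

has bounded $F$, so the minimizers of $\Phi_f$ are cheap. It differs from equal sharing by the unbounded factor $j^\eta$. Nevertheless, in an undirected multicast game its minimizers are nearly stable for the true costs.

**Theorem 2 (Designed potential for multicast networks).** *Consider a multicast game. Let $f$ be as in (3) with $0\le\eta\le1/18$, and let $a$ minimize $\Phi_f$.*

- *i) $C(a)\le(2\ln F(n)+8)\,C(a^{\rm opt})$.*
- *ii) $a$ is a $(1+18\eta)$-approximate equilibrium for the equal share costs $J_i$.*

For $\eta>0$ we have $F(n)\le1+1/\eta$. The choices $\eta=0$ and $\eta=\varepsilon/18$ give the following.

**Corollary 1.** *For all $n\ge 2$ and $0<\varepsilon\le1$,*

$${\rm PoS}^{\rm mult}_0(n)\le2\ln H(n)+8,\qquad{\rm PoS}^{\rm mult}_\varepsilon(n)\le2\ln(1+18/\varepsilon)+8.$$

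**Remark 3.** Modified potentials were used to select approximate equilibria in [15], where stability follows from comparing modified and true costs resource by resource. For (3), that comparison gives only a factor $n^\eta$. We instead combine deviations of groups of every size, with multipliers that turn the designed costs back into equal shares. The argument needs undirected edges: in directed multicast games, rescaling the example of [1] gives a lower bound of $H(n)/(1+\varepsilon)$.

## V. The case of broadcast networks

Broadcast games have constant price of stability [10], but their potential minimizers can be much more expensive. The next result limits how far Theorem 1 can be improved without selecting a different equilibrium.

**Theorem 3 (Lower bound for potential minimizers).** *Let $L\ge2$ be an integer and let $\ln n\ge(2L+2)^L$. There is a broadcast game with $n$ agents in which every minimizer $a$ of $\Phi$ satisfies $C(a)\ge\frac L6\,C(a^{\rm opt})$. The worst-case ratio for potential minimizers is therefore $\Omega(\log\log n/\log\log\log n)$.*

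**Remark 4.** Kawase and Makino [12] studied this ratio for broadcast games and placed it between $\Omega(\sqrt{\log\log n})$ and $O(\sqrt{\log n})$. Theorems 1 and 3 improve both sides. Our instance is in the spirit of their lower bound, and uses the recursive halving familiar from online Steiner trees [19].

## VI. Conclusions and Remarks

Designed cost sharing rules, combined with linear programs over load profiles, show that the price of stability of undirected network design is $O(\log\log n)$. Undirected networks thus behave exponentially better than directed ones. In multicast networks, any fixed tolerance in the equilibrium condition removes the dependence on $n$.

We have not determined whether the price of stability of exact equilibria is constant, in either general or multicast networks. By Theorem 3, a constant bound cannot come from minimizers of $\Phi$. Our results concern existence, and do not give a polynomial-time algorithm for finding the equilibria.

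## Appendix A. Proofs of Lemmas 1 and 2

Throughout the appendices, deviating agents are assigned walks. Each walk contains a simple path with the same ends, and passing to that path can only lower the loads.

*Proof of Lemma 1.* i) Since $1\le F(j)\le F(n)$ for $j\in[n]$,

$$C(a)\le\Phi_f(a)\le\Phi_f(a^{\rm opt})\le F(n)C(a^{\rm opt}).$$

ii) Let $P\subseteq a_i$ and $Q\subseteq a_h$ be the subpaths between the two vertices. If agent $i$ replaces $P$ by $Q$, every edge of $P\setminus Q$ loses a user, and only edges of $Q\setminus P$ can gain one. Minimality gives

$$\sum_{e\in P\setminus Q}c_ef(|a|_e)\le\sum_{e\in Q\setminus P}c_ef(|a|_e+1).$$

Add the symmetric inequality for agent $h$. Since $f$ is strictly decreasing and costs are positive, $P=Q$. ∎

*Proof of Lemma 2.* Multiply constraint $k<n$ by $1/F(k)-1/F(k+1)$, multiply constraint $n$ by $1/F(n)$, and add. The multipliers with $k\ge j$ sum to $1/F(j)$, so the left side becomes $\sum_j\theta(j)$. The right side becomes

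$$\gamma+\beta+\beta\sum_{k<n}\Big(1-\frac{F(k)}{F(k+1)}\Big)\le\gamma+\beta+\beta\ln F(n),$$

where we used $1-x\le\ln(1/x)$. ∎

## Appendix B. A spanner lemma

For edge lengths $\ell_e>0$ and an edge set $X$, write $\ell(X)=\sum_{e\in X}\ell_e$.

**Lemma 3.** *Let $B$ be a set of edges in an undirected graph. Let $Q_1,\dots,Q_m$ be paths with at least one edge each, where $2m\le2^q$. Suppose that each end of each $Q_h$ lies in a connected component of $B$ of total length at least $\ell(Q_h)$.*

*Then there is an edge set $R\supseteq B$ with $\ell(R)\le4q\,\ell(B)$, in which the ends of each $Q_h$ are joined by a walk of length at most $16q\,\ell(Q_h)$.*

*Proof.* Let $b=\ell(B)$. Every $Q_h$ has length at most $b$. Start with $R=B$ and add all paths of length at most $b/2^{q-1}$. Their total length is at most $b$, and each serves as its own walk.

The other paths fall into $q-1$ classes, with lengths in $(d/2,d]$ for $d=b,b/2,\dots,b/2^{q-2}$. We treat each class separately.

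*Centers.* Among the ends of the paths in the class, choose a maximal set $Z$ with pairwise distances in $B$ greater than $d$. Assign each end to a center in $Z$ at distance at most $d$ in $B$.

View each edge $e\in B$ as an interval of length $\ell_e$. The balls in $B$ of radius $d/2$ around the centers are disjoint. Each contains either a path of length $d/2$ or the whole component of its center, whose length exceeds $d/2$. Hence $|Z|\le2b/d$.

*Links.* Build a graph on $Z$ by scanning the paths of the class. If the centers of a path's two ends are distinct and not yet joined by at most $2q$ links, link them and add the path to $R$. The resulting graph has no cycle of length at most $2q$.

This graph has at most $2|Z|$ links. Otherwise, repeatedly deleting vertices of degree at most two would leave a nonempty subgraph of minimum degree at least three. In that subgraph, the non-backtracking walks of length $q$ from one vertex have distinct ends. There are at least $3\cdot2^{q-1}>2m\ge|Z|$ such walks, a contradiction.

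The class therefore adds length at most $2|Z|d\le4b$. In total, $\ell(R)\le2b+4(q-1)b\le4qb$.

*Distances.* Each link corresponds to a walk in $R$ of length at most $3d$ between its centers. The ends of any $Q_h$ in the class are thus joined by a walk of length at most

$$2d+2q\cdot3d\le8qd\le16q\,\ell(Q_h).\qquad∎$$

## Appendix C. Proof of Theorem 1

### Proof of part i)

Let $a$ minimize $\Phi$. Let $U$ and $O$ be the sets of edges used by $a$ and by $a^{\rm opt}$. Since $H(n)\le q$, Lemma 1 gives

$$C(a^{\rm opt})\le C(a)\le q\,C(a^{\rm opt}).\tag{4}$$

Fix $k\in[n]$ and set $K=Ak$. On $U\cup O$ define

$$\kappa_e=\begin{cases}K&e\in O,\\ \min(|a|_e,K)&e\in U\setminus O,\end{cases}\qquad\ell_e=\frac{c_e}{\kappa_e}.$$

Number the agents so that $\ell(a_1)\ge\dots\ge\ell(a_n)$.

**Step 1: sampling.** Sample each agent independently with probability $1/K$. Let $B$ consist of $O$ and the paths of the sampled agents. An edge $e\in U\setminus O$ belongs to $B$ with probability at most $\min(|a|_e/K,1)=\kappa_e/K$. Therefore

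$$\mathbb E\,\ell(B)\le\frac{C(a^{\rm opt})+C(a)}K\le\frac{2C(a)}K.\tag{5}$$

Call an edge of $a_i$ *covered for $i$* if it lies on the path of a sampled agent $h\le i$. The *segments* of agent $i$ are the maximal nonempty subpaths of $a_i$ consisting of edges not covered for $i$.

A sampled agent has no segments. For any other agent $i$, Lemma 1 ii) shows that the covered edges form a union of at most $i-1$ subpaths of $a_i$. Thus there are at most $n^2$ segments in total.

Let $D_i$ be the total length of the segments of agent $i$, and let $D=\sum_iD_i$. An edge $e$ is uncovered for its $p$-th user with probability $(1-1/K)^p$. The expected number of users for which it is uncovered is at most $\min(|a|_e,K)\le\kappa_e$. Hence

$$\mathbb E\,D\le C(a).\tag{6}$$

**Step 2: rerouting.** Fix the sample. Since $O\subseteq B$, the terminals $s_i,t_i$ lie in one component of $B$. If this component has total length less than $D_i$, send agent $i$ along a path inside it. Call this path a *detour*. Its length is less than $D_i$.

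Consider any other agent $i$, and let $Q$ be one of its segments. Each end of $Q$ is of one of two kinds:

- It is $s_i$ or $t_i$. Then its component in $B$ has length at least $D_i\ge\ell(Q)$.
- It lies on the path of a sampled agent $h\le i$. Then its component has length at least $\ell(a_h)\ge\ell(a_i)\ge\ell(Q)$.

Since $2n^2\le2^q$, Lemma 3 applies to the segments of all these agents, in the graph $U\cup O$. It yields a set $R\supseteq B$. Each of these agents keeps its covered edges and replaces each segment by the walk given by the lemma. We call these walks detours as well.

Let $a'$ be the resulting allocation, and let $y_e$ count the traversals of $e$ by all detours. Then $a'$ uses only edges of $R$, and

$$|a'|_e\le|a|_e+y_e,\qquad\sum_e\ell_ey_e\le16qD,\qquad\ell(R)\le4q\,\ell(B).\tag{7}$$

**Step 3: an inequality for each edge.** Fix $e\in U\cup O$, and write $j=|a|_e$ and $j'=|a'|_e$. We claim that

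$$
\begin{aligned}
H(j')-H(j)\le{}&-H(j)\mathbb 1[j\le k]+(H(k)+2\alpha)\mathbb 1[e\in O]+\alpha\mathbb 1[k<j\le A^3k]\\
&+\frac{\mathbb 1[e\in U]}A+\frac{y_e}{A\kappa_e}+\frac{qk}{\kappa_e}\mathbb 1[e\in R].
\end{aligned}\tag{8}
$$

Suppose first that $e\notin O$ and $j\le k$. Then $\kappa_e=j\le k$ and $H(j')\le H(n)\mathbb 1[e\in R]\le q\mathbb 1[e\in R]$. This gives (8).

In the other cases we use

$$H(j')\le H(j+y_e)\le H(j+A\kappa_e)+\frac{y_e}{A\kappa_e}.$$

The last inequality holds because every increment of $H$ beyond $j+A\kappa_e$ is smaller than $1/(A\kappa_e)$. There are three cases.

- If $e\in O$ and $j\le k$, then $H(j+A\kappa_e)\le H((1+A^2)k)\le H(k)+2\alpha$.
- If $e\in O$ and $j>k$, then $H(j+A\kappa_e)-H(j)\le\ln(1+A^2)\le2\alpha$.
- If $e\notin O$ and $j>k$, then $H(j+A\kappa_e)-H(j)\le\ln(1+A\kappa_e/j)$. This is at most $\alpha$, because $\kappa_e\le j$. When $j>A^3k$ it is at most $1/A$, because $\kappa_e\le Ak$.

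This proves (8).

**Step 4: summation.** Multiply (8) by $c_e$ and sum over $U\cup O$. The left side is $\Phi(a')-\Phi(a)\ge0$. By (4)–(7), the expected contribution of the second line of (8) is at most

$$\frac{C(a)}A+\frac{16q\,C(a)}A+qk\cdot4q\cdot\frac{2C(a)}K=\frac{1+16q+8q^2}{A}\,C(a)\le\frac{C(a)}q\le C(a^{\rm opt}).$$

Taking expectations and dividing by $C(a^{\rm opt})$ gives

$$0\le-\sum_{j\le k}H(j)\theta(j)+H(k)+2\alpha+\alpha\!\!\sum_{k<j\le A^3k}\!\!\theta(j)+1.$$

This is the $k$-th constraint of (1). ∎

### Proof of part ii)

Let $\theta$ be feasible for (1), and set $P(k)=\sum_{j\le k}H(j)\theta(j)$. The constraint in (1) also holds for $k>n$, because its left side is constant for $k\ge n$.

Let $k_0$ be the least integer with $H(k_0)\ge3\alpha$. Then $H(k_0)\le3\alpha+1$. Define

$$\mu=\max_{k\ge k_0}\frac{P(k)}{H(k)}.$$

The maximum exists because $P$ is eventually constant. At a maximizer $k$,

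$$\sum_{k<j\le A^3k}\theta(j)\le\frac{P(A^3k)-P(k)}{H(k)}\le\mu\,\frac{H(A^3k)-H(k)}{H(k)}\le\frac{3\alpha\mu}{H(k)}\le\mu.$$

Since $\alpha\ge1$ and $H(k)\ge3\alpha$, the $k$-th constraint now yields

$$\mu H(k)\le H(k)+2\alpha+1+\alpha\mu\le2H(k)+\frac\mu3H(k).$$

Thus $\mu\le3$. For $k<k_0$ we have $P(k)\le P(k_0)\le9\alpha+3$. It follows that $P(k)\le3H(k)+9\alpha+3$ for all $k$.

Apply Lemma 2, with $H(n)\le q$ and $\alpha\le\ln26+3\ln q$. We obtain

$$\sum_j\theta(j)\le3(1+\ln q)+9\alpha+3\le30\ln q+36.$$

Minimizers of $\Phi$ are Nash equilibria, so the bound on ${\rm PoS}(n)$ follows. ∎

## Appendix D. Proof of Theorem 2

### Proof of part i)

Extend $F$ linearly between integers. It is increasing and concave with $F(0)=0$. Hence $F$ is subadditive and $F(x)/x$ is non-increasing. Since $f(j)\le1/j$, we also have $F(y)-F(x)\le\ln(y/x)$ for integers $y\ge x\ge1$.

Fix $k\in[n]$ and set $K=6k$. The optimal network $O$ is a tree containing $r$ and all sources. Take a closed walk that traverses each edge of $O$ twice, and list the agents in the order in which their sources are first visited.

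Cut the list into consecutive groups of $K$ agents, leaving fewer than $K$ agents over. Each group spans a portion of the walk, and each edge of $O$ belongs to at most two portions.

We aggregate each group at a random member, as in buy-at-bulk algorithms [16]. Each group chooses a uniformly random leader. Its members travel within their portion to the leader's source and then follow the leader's path in $a$. The leftover agents use $O$. The new allocation $a'$ satisfies

$$|a'|_e\le3K\,\mathbb 1[e\in O]+X_e,$$

where $X_e$ is $K$ times the number of leaders that use $e$ in $a$.

Write $j=|a|_e$. Then $\mathbb E X_e\le j$, so $\mathbb EF(X_e)\le F(j)$ by Jensen's inequality.

For $j\le k$ we can say more. The variable $X_e$ is either zero or at least $K$, and $F(K)\le F(k)+\ln6\le3F(k)$. Therefore

$$\mathbb EF(X_e)\le j\,\frac{F(K)}K\le j\,\frac{F(k)}{2k}\le\frac{F(j)}2.$$

Subadditivity and $\Phi_f(a)\le\mathbb E\,\Phi_f(a')$ now give

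$$\sum_{j\le k}F(j)\theta(j)\le2F(18k)\le2F(k)+2\ln18\le2F(k)+6.$$

Lemma 2 with $\beta=2$ and $\gamma=6$ completes the proof. ∎

### Proof of part ii)

For $\eta=0$, the allocation $a$ minimizes $\Phi$ and is a Nash equilibrium. Assume $\eta>0$. Fix an agent $i$ and an alternative path $a_i'$, and write $j_e=|a|_e$.

**Step 1: group deviations.** Let $v_h$ be the first vertex of $a_h$ that lies on $a_i$. Both paths end at $r$, so by Lemma 1 ii) they coincide from $v_h$ onward.

Order the agents by the position of $v_h$ along $a_i$, starting from $s_i$. Then each edge $e\in a_i$ is used by exactly the first $j_e$ agents.

For $k\in[n]$, let each agent $h$ among the first $k$ follow its path to $v_h$, walk backward along $a_i$ to $s_i$, and then follow $a_i'$. The new loads are at most

$$|j_e-k|\ \text{ on }a_i\setminus a_i',\qquad\max(j_e,k)\ \text{ on }a_i\cap a_i',\qquad j_e+k\ \text{ on }a_i'\setminus a_i.$$

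No other load increases. Since $a$ minimizes $\Phi_f$,

$$
\begin{aligned}
\sum_{e\in a_i\setminus a_i'}c_e\big[F(j_e)-F(|j_e-k|)\big]\le{}&\sum_{e\in a_i\cap a_i'}c_e\big[F(\max(j_e,k))-F(j_e)\big]\\
&+\sum_{e\in a_i'\setminus a_i}c_e\big[F(j_e+k)-F(j_e)\big].
\end{aligned}\tag{9}
$$

The three load bounds increase with $k$ for $k\ge n$. Hence (9) holds for every $k\ge1$.

**Step 2: multipliers.** Define

$$\lambda_k=\frac{k^\eta-(k-1)^\eta}k,\qquad k\ge1.$$

These are chosen so that

$$f(j)\sum_{k\le j}k\lambda_k=\frac1j.\tag{10}$$

For $k\ge2$, the mean value theorem gives $\lambda_k\le\eta(k-1)^{\eta-1}/k\le2\eta k^{\eta-2}$. In particular,

$$\sum_{k\ge2}\lambda_k\le\frac{2\eta}{1-\eta}\le3\eta.$$

For $j\ge1$ we have $F(j+k)-F(j)\le j^{-\eta}\ln(1+k/j)\le j^{-\eta}\sqrt{k/j}$. Comparing the resulting sum with an integral gives

$$\sum_{k>j}\lambda_k\big[F(j+k)-F(j)\big]\le2\eta j^{-\eta-1/2}\sum_{k>j}k^{\eta-3/2}\le\frac{2\eta}{(1/2-\eta)j}\le\frac{5\eta}j.\tag{11}$$

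**Step 3: an inequality for each edge.** Multiply (9) by $\lambda_k$ and sum over $k\ge1$. The sums converge absolutely, because $F$ is bounded and $\sum_k\lambda_k<\infty$. We bound the coefficient of $c_e$, writing $j=j_e$.

- Let $e\in a_i\setminus a_i'$. For $k\le j$ the bracket is at least $kf(j)$. For $k>j$ it is at least $-[F(j+k)-F(j)]$. By (10) and (11), the coefficient is at least $(1-5\eta)/j$.
- Let $e\in a_i\cap a_i'$. Only the terms with $k>j$ are nonzero. By (11), the coefficient is at most $5\eta/j$.
- Let $e\in a_i'\setminus a_i$, and put $m=j+1$. For $k\le m$ the bracket is at most $kf(m)$. For $k>m$ it is at most $f(m)+F(m+k)-F(m)$. Since $f(m)\le1/m$, the coefficient is at most $(1+3\eta+5\eta)/m$.

Add $(1-5\eta)\sum_{e\in a_i\cap a_i'}c_e/j_e$ to both sides of the resulting inequality. This gives

$$(1-5\eta)J_i(a)\le(1+8\eta)J_i(a_i',a_{-i}).$$

Finally, $(1+8\eta)/(1-5\eta)\le1+18\eta$ for $\eta\le1/18$. ∎

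## Appendix E. Proof of Theorem 3

**The instance.** Set $\rho=1+1/L$. The vertices are the multiples of $2^{-L}$ in $[0,1]$, with $0$ and $1$ identified as the root, of level $0$.

For $p\in[L]$, the $2^{p-1}$ odd multiples of $2^{-p}$ have *level* $p$. Each such vertex $v$ is joined to $v-2^{-p}$ and to $v+2^{-p}$ by edges of level $p$, each of cost $\rho^p2^{-p}$.

Each vertex $v$ of level $p$ has $m_p$ agents: one at $v$ and the others at separate leaves attached to $v$. Let $M_p$ be the total number of agents at levels $p,\dots,L$. Define

$$m_L=1,\qquad m_p=(3M_{p+1})^{L+1}\quad(p<L).$$

Since $\ln x<H(x)<\ln(3x)$ for $x\ge1$,

$$H(m_p)>(L+1)H(M_{p+1})\qquad(p<L).\tag{12}$$

Moreover $3M_L\le3^L$, and $3M_p\le3\cdot2^Lm_p\le(3M_{p+1})^{2L+2}$ for $p<L$. Hence $\ln M_1\le(2L+2)^L\le\ln n$. Attach $n-M_1$ further leaves to the root, with one agent each.

Give the leaf edges positive costs that total at most $1/4$. Together with the edges of level $L$, they connect all vertices. Therefore

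$$C(a^{\rm opt})\le\rho^L+\tfrac14<3.$$

**The potential minimizers.** Let $a$ minimize $\Phi$. By Lemma 1 ii), all agents that pass through a vertex continue from it along the same path. We show by induction on $p$ that the path from each vertex of level $p$ starts with an edge of level $p$.

Fix a vertex $v$ of level $p$, and let $I=(v-2^{-p},v+2^{-p})$. The ends of $I$ have level below $p$ and separate the vertices in $I$, with their leaves, from the rest of the graph. By induction, the paths from these ends visit only vertices of level below $p$. Thus edges that meet $I$ are used only by the agents of vertices in $I$. All these vertices except $v$ have level above $p$.

Let $Q$ be the initial part of the path from $v$, up to the first end $u$ of $I$ that it reaches. If $p=L$, then $Q$ is a single edge of level $L$.

Let $p<L$, and suppose that $Q$ is not a single edge of level $p$. Then all its edges have level above $p$. They cover a distance of at least $2^{-p}$, so $Q$ costs at least $\rho^{p+1}2^{-p}$.

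Move the $m_p$ agents of $v$ from $Q$ to the edge $\{v,u\}$ of level $p$. Each edge of $Q$ carries at most $M_{p+1}$ other agents. By (12), the potential on $Q$ falls by at least

$$\rho^{p+1}2^{-p}\big[H(m_p)-H(M_{p+1})\big]>\rho^p2^{-p}H(m_p).$$

The potential on $\{v,u\}$ rises by at most $\rho^p2^{-p}H(m_p)$. This contradicts minimality and completes the induction.

Consequently $a$ uses at least $2^{p-1}$ edges of each level $p$, and

$$C(a)\ge\sum_{p=1}^L2^{p-1}\rho^p2^{-p}\ge\frac L2\ge\frac L6\,C(a^{\rm opt}).$$

The largest $L$ with $(2L+2)^L\le\ln n$ is $\Theta(\log\log n/\log\log\log n)$. ∎
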